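\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Span}{{\rm Span}}

\title{Linear independence of finite zeta values\\ and finite Dirichlet $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The finite zeta value $Z(k)$ of Kaneko and Zagier is the sequence of residues $B_{p-k}/k \bmod p$, considered up to finitely many primes $p$. A basic problem of the theory is to show that at least one $Z(k)$ is non-zero, that is, that for some odd $k\geq 3$ infinitely many primes $p$ do not divide the Bernoulli number $B_{p-k}$.

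We prove that $1$ and the values $Z(k)$ with $k\leq s$ span a rational vector space of dimension at least $\frac1{100}(s/\log s)^{2/3}$. A bound of the same order holds along any set of primes of positive upper density, and for the finite analogues of Dirichlet $L$-values and Hurwitz zeta values. The proof combines a Pad\'e approximation problem, a zero estimate for a difference module, and a determinant divisible by high powers of many primes.
\end{abstract}

\noindent{\bf MSC 2020:} 11J72 (Primary); 11B68, 11M32, 41A21 (Secondary).

\bigskip

This paper deals with the Bernoulli numbers $B_{p-k}$ modulo $p$, where $k$ is fixed and the prime $p$ varies. They are the counterparts modulo primes of the values $\zeta(k)$, and we first recall what is known about those.

Ball and Rivoal \cite{BR} showed that the $\zeta(k)$ with $k\leq s$ odd span a $\Q$-vector space of dimension $\gg\log s$, and Fischler \cite{Fischler} raised this to $\gg\sqrt{s/\log s}$. The number of irrational values among them is studied in \cite{FSZ, LaiYu, FLSZ}. Very recently their algebraic independence has been announced, as part of a formal development by OpenAI on complex periods (see the account in \cite{Xiang}). For the $p$-adic values $\zeta_p(k)$ with $p$ fixed, Sprang \cite{SprangDuke} obtained a logarithmic lower bound for the dimension, and Lai and Sprang \cite{LaiSprang} found $\gg\sqrt{s/\log s}$ irrational values. None of these statements says anything about the residues of $\zeta_p(k)$ modulo a varying prime $p$.

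\bigskip

Such residues live in the $\Q$-algebra
$$\calA=\Big(\prod_p\Fp\Big)\Big/\Big(\bigoplus_p\Fp\Big).$$
Following Kaneko and Zagier (see \cite{Kaneko}), put
$$Z(k)=\Big(\frac{B_{p-k}}{k}\bmod p\Big)_p\in\calA\qquad(k\geq2).$$
This is the class of $(\zeta_p(k)\bmod p)_p$, and it vanishes when $k$ is even. It governs all finite double zeta values, since \cite{Hoffman, Zhao}
\begin{equation}\label{eqdouble}
\Big(\sum_{0<m<n<p}\frac1{m^an^b}\bmod p\Big)_p=(-1)^b\binom{a+b}{a}Z(a+b).
\end{equation}

One expects $1,Z(3),Z(5),\ldots$ to be linearly independent over $\Q$. However, even the existence of a non-zero finite multiple zeta value of positive weight is recorded as an open problem in \cite{Kaneko, Seki}. It would follow from the existence of infinitely many regular primes. Irrationality and transcendence in $\calA$ have been investigated by Rosen \cite{Rosen}, Anzawa and Funakura \cite{AF}, and Luca and Zudilin \cite{LZ}, for sequences of other kinds. We know of no published result that rules out $Z(k)=0$ for all $k$. Our first theorem does so, with a lower bound that is a power of the weight.

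\begin{Th}\label{th1}
For every integer $s\geq2$,
$$\dim_\Q\Span_\Q\Big(\{1\}\cup\{Z(k),\ 3\leq k\leq s,\ k\mbox{ odd}\}\Big)\geq\frac1{100}\Big(\frac{s}{\log s}\Big)^{2/3}.$$
\end{Th}

Thus $Z(k)\notin\Q$ for infinitely many odd $k$, and for at least one $k<10^4$. By \eqref{eqdouble}, all finite double zeta values of these weights are non-zero and irrational. We do not decide the question for any prescribed $k$, and the expected dimension, which is about $s/2$, remains out of reach.

\bigskip

Theorem \ref{th1} extends to periodic coefficients and to subsets of the primes. Let $f:\Z\to\Q$ be periodic of period $N\geq1$. Its Bernoulli polynomials and numbers are given by
\begin{equation}\label{eqgen}
\sum_{a=1}^Nf(a)\frac{te^{(a+y)t}}{e^{Nt}-1}=\sum_{j\geq0}B_{j,f}(y)\frac{t^j}{j!},\qquad
B_{j,f}=B_{j,f}(0)=N^{j-1}\sum_{a=1}^Nf(a)B_j\Big(\frac aN\Big),
\end{equation}
and we put $Z(f,k)=(B_{p-k,f}/k\bmod p)_p$ for $k\geq2$. For $f=1$ this is $Z(k)$. The indicator function of a residue class gives the finite analogue of a Hurwitz zeta value.

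If $\calP$ is an infinite set of primes, let $\calA_\calP$ be the quotient of $\calA$ in which only the primes of $\calP$ are kept. The upper density of $\calP$ is $\limsup_{x\to\infty}\#\{p\in\calP,\ p\leq x\}/\pi(x)$.

\begin{Th}\label{th2}
Let $f:\Z\to\Q$ be a non-zero function of period $N$, and let $\calP$ be a set of primes of upper density $\eta>0$. For every integer $s\geq2$, the images of $1,Z(f,2),\ldots,Z(f,s)$ in $\calA_\calP$ span a $\Q$-vector space of dimension at least
$$\frac1{100}\Big(\frac{\eta s}{N\log s}\Big)^{2/3}.$$
\end{Th}

The uniformity in $\calP$ has consequences that can be stated without the ring $\calA$.

\begin{Cor}\label{cor1}
Let $s\geq3$.
\begin{itemize}
\item[$(i)$] For at least $\frac1{160}(s/\log s)^{2/3}-1$ odd integers $k$ with $3\leq k\leq s$, the primes $p$ that do not divide $B_{p-k}$ have upper density at least $1/s$.
\item[$(ii)$] The primes $p$ that divide $B_{p-k}$ for all odd $k$ with $3\leq k\leq s$ have upper density at most $1000(\log s)/s$.
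\end{itemize}
\end{Cor}

If $\chi$ is a Dirichlet character with values in a number field $K$, then $Z(\chi,k)\in\calA\otimes_\Q K$ is defined by linearity in $f$.

\begin{Cor}\label{cor2}
Let $\chi$ be a Dirichlet character modulo $N$, and let $s\geq2$. At least $\frac1{100}(s/(N\log s))^{2/3}-1$ of the elements $Z(\chi,2),\ldots,Z(\chi,s)$ are linearly independent over~$\Q$.
\end{Cor}

The proof rests on one observation. Modulo $p$, the first $s$ Taylor coefficients of $B_{p-1,f}(y)-B_{p-1,f}$ at a multiple of $N$ are rational combinations of $1,Z(f,2),\ldots,Z(f,s)$, with coefficients that do not depend on $p$. We differentiate this polynomial, dilate its variable, and multiply it by polynomials of small degree. The degree stays close to $p$, so the Taylor coefficients at $n$ points form a matrix whose rank drops modulo every prime up to a constant times $sn$. If the $Z(f,k)$ span a small space, this gives a non-zero integer with too many prime factors for its size.

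Several ingredients come from earlier work. Dilations are used to produce many linear forms in the same zeta values in \cite{Zudilin, Sprang, FSZ}. Working with many derivatives while keeping denominators of size $s^{O(n)}$ is a feature of \cite{Fischler}. The use of $x^p$ as a constant for differentiation belongs to Stepanov's method, as in \cite{HBHeilbronn}. The zero estimate follows the pattern of Shidlovsky's lemma \cite[Chapter 3]{Shidlovsky}, with a shift in place of the derivation. The final step is an interpolation determinant in the sense of Laurent \cite{Laurent}, estimated at finite places as in \cite{HBDet}.

\bigskip

Section \ref{secdio} constructs the matrices, whose properties are collected in Proposition \ref{propdio}. Section \ref{seccrit} contains the determinant criterion. The two are put together in \S\ref{secded}.

\section{Diophantine construction}\label{secdio}

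After stating Proposition \ref{propdio}, we define the linear forms and reduce them modulo $p$ in \S\ref{subsecforms}. Their independence is established in \S\S\ref{subsecshid} and \ref{subsecpade}, and their height is bounded in \S\ref{subsecarith}.

\subsection{Statement of the result}\label{subsecstate}

Fix a non-zero function $f:\Z\to\Q$ of period $N$, an infinite set $\calP$ of primes, and an integer $s\geq1000$. Let $V\subset\calA_\calP$ be the $\Q$-span of $1,Z(f,2),\ldots,Z(f,s)$, and let $\delta\geq1$ be its dimension. Choose a basis $\theta_0=1,\theta_1,\ldots,\theta_{\delta-1}$ of $V$. Represent each $\theta_b$ by integers $(\theta_{b,p})_{p\in\calP}$, with $\theta_{0,p}=1$.

Throughout \S\ref{secdio}, the integer $n$ is sufficiently large in terms of all these data. We put
\begin{equation}\label{eqparam}
T=\lfloor s/2\rfloor,\qquad M=(T-1)n,\qquad D=\lfloor 6N\sqrt\delta\,n\rfloor.
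\end{equation}

\begin{Prop}\label{propdio}
There are integer matrices $L_0,\ldots,L_{\delta-1}$, each with $M$ rows and with the same number of columns, such that:
\begin{itemize}
\item[$(i)$] The rows of $L_0$ are linearly independent modulo the $\Q$-span of the rows of $L_1,\ldots,L_{\delta-1}$.
\item[$(ii)$] All entries have absolute value at most $s^{7D}$.
\item[$(iii)$] For every $p\in\calP$ with $p>D$, the reduction modulo $p$ of $\sum_{b=0}^{\delta-1}\theta_{b,p}L_b$ has rank at most $p+D+1$.
\end{itemize}
\end{Prop}

The construction involves two more parameters:
\begin{equation}\label{eqJW}
J=\lceil\sqrt\delta\,\rceil\qquad\mbox{and}\qquad W=2NJn\leq4N\sqrt\delta\,n.
\end{equation}
We also write
\begin{equation}\label{eqcoord}
Z(f,k)=\sum_{b=0}^{\delta-1}z_{k,b}\,\theta_b\qquad(2\leq k\leq s)
\end{equation}
with $z_{k,b}\in\Q$, and we let $c_0$ be a common denominator of the $z_{k,b}$ and of the values of $f$. Since $n$ is large, every $p\in\calP$ with $p>D$ is prime to $s!\,c_0N$, and the relations \eqref{eqcoord} hold in the component of index $p$.

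\subsection{Construction of the linear forms}\label{subsecforms}

Let $p\in\calP$ with $p>D$. By the von Staudt--Clausen theorem, $B_{j,f}$ is $p$-integral for $j\leq p-2$. Hence the polynomial
$$\beta_p(y)=B_{p-1,f}(y)-B_{p-1,f}=\sum_{t=1}^{p-1}\binom{p-1}{t}B_{p-1-t,f}\,y^t$$
has $p$-integral coefficients.

\begin{Lem}\label{lembern}
Let $\nu$ be a multiple of $N$ with $0\leq\nu<p$. Then in $\Fp[[y]]$ we have
$$\beta_p(\nu+y)=\sum_{t=1}^{s-1}(-1)^tB_{p-1-t,f}\,y^t-\sum_{a=1}^{\nu}\frac{af(a)}{(y+a)^2}+O(y^s).$$
\end{Lem}

\begin{proof}
Multiplying the series in \eqref{eqgen} by $e^{\nu t}-1$ gives
$$\beta_p(\nu+y)=\beta_p(y)+(p-1)\sum_{a=1}^\nu f(a)(y+a)^{p-2}.$$
Modulo $p$ we have $\binom{p-1}{t}=(-1)^t$ and $(y+a)^{p-2}=(y^p+a)/(y+a)^2$. The lemma follows because $p>s$.
\end{proof}

We now copy this expansion in characteristic zero. Let
$$g(y)=\sum_{t=1}^{s-1}(-1)^t(t+1)Z(f,t+1)\,y^t\in V\otimes\Q[y].$$
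For $1\leq d\leq J$ and $m\geq0$, define an element of $V\otimes\Q(x)$ by
\begin{equation}\label{eqH}
H_{d,m}(x)=g\big(Nd(x-m)\big)-\sum_{a=1}^{Ndm}\frac{af(a)}{(Nd(x-m)+a)^2}.
\end{equation}
Its poles have order at most 2, and they lie among the points where $Ndx\in\{0,1,\ldots,Ndm-1\}$. For $m\leq n$ they are therefore cancelled by
$$Q_d(x)=\binom{Ndx}{Ndn}^2,$$
a polynomial of degree $2Ndn\leq W$.

\bigskip

Let $\calM$ be the $\Q(x)$-vector space of dimension $q=JT+2$ whose basis consists of the symbols
$$\one,\qquad\mu,\qquad h_{d,k}\quad(1\leq d\leq J,\ 0\leq k<T).$$
For each $m\geq0$, let $F\mapsto F_m$ be the $\Q(x)$-linear map from $\calM$ to $V\otimes\Q(x)$ that sends $\one$ to $1$, $\mu$ to $m$, and $h_{d,k}$ to the derivative $H_{d,m}^{(k)}$. Put
$$e_{d,k}=\sum_{j=0}^k\binom kjQ_d^{(k-j)}h_{d,j},\qquad\mbox{so that}\qquad(e_{d,k})_m=(Q_dH_{d,m})^{(k)}.$$
The elements $\one$, $\mu$, $e_{d,k}$ form another basis of $\calM$. Let $\calL$ be the $\Q[x]$-module they generate. If $F\in\calL$ and $m\leq n$, then $F_m$ is a polynomial with coefficients in $V$.

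For $F=P\one+P^*\mu+\sum P_{d,k}e_{d,k}$ with coefficients in $\Q(x)$, we set
$$\deg F=\max\Big(\deg P,\ \deg P^*,\ W+\max_{d,k}\deg P_{d,k}\Big).$$
Here the degree of a rational function is that of its numerator minus that of its denominator. Let $\calL_D$ be the $\Q$-vector space of all $F\in\calL$ with $\deg F\leq D$. It has the basis
\begin{equation}\label{eqbasis}
\binom xi\one,\quad\binom xi\mu\quad(0\leq i\leq D),\qquad\binom xie_{d,k}\quad(0\leq i\leq D-W).
\end{equation}

For $1\leq m\leq n$, we define linear forms $\lambda_{b,m,t}:\calL\to\Q$ by
$$F_m(x)=\sum_{t\geq0}\ \sum_{b=0}^{\delta-1}\lambda_{b,m,t}(F)\,\theta_b\,(x-m)^t.$$
Let $\Lambda_b$ be the rational matrix with entries $\lambda_{b,m,t}(F)$. Its $M$ rows are indexed by the pairs $(m,t)$ with $1\leq m\leq n$ and $1\leq t<T$, and its columns by the elements $F$ of \eqref{eqbasis}. We shall take $L_b=\Omega\Lambda_b$, where $\Omega$ is the common denominator found in \S\ref{subsecarith}.

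\begin{Lem}\label{lemrank}
Let $p\in\calP$ with $p>D$. The matrices $\Lambda_b$ are $p$-integral, and $\sum_b\theta_{b,p}\Lambda_b$ has rank at most $p+D+1$ modulo $p$.
\end{Lem}

\begin{proof}
Since $p>D\geq W$, the polynomials $\binom xi$ and $Q_d$ are $p$-integral. So are the coordinates in the basis $(\theta_b)$ of the Taylor coefficients of $H_{d,m}$ at $m$. This proves the first assertion.

To the three kinds of elements $F$ in \eqref{eqbasis} we attach the following polynomials $\widetilde F\in\Fp[x]$:
$$\binom xi,\qquad\binom xix^p,\qquad\binom xi\big(Q_d(x)\beta_p(Ndx)\big)^{(k)}.$$
They have degree at most $p+D$ and do not depend on $m$.

Replace each $\theta_b$ by $\theta_{b,p}$ and reduce modulo $p$. By \eqref{eqcoord} and Lemma \ref{lembern}, applied with $\nu=Ndm$ and $y=Nd(x-m)$, the function $H_{d,m}$ becomes $\beta_p(Ndx)+O((x-m)^s)$. Also $x^p=m+(x-m)^p$ in $\Fp[x]$. As $s-k\geq T$, it follows that $F_m$ becomes $\widetilde F+O((x-m)^T)$.

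Hence the column of index $F$ in $\sum_b\theta_{b,p}\Lambda_b$ reduces to the vector of Taylor coefficients of $\widetilde F$, of orders $1,\ldots,T-1$, at the points $1,\ldots,n$. This vector depends linearly on $\widetilde F$, which lies in a space of dimension $p+D+1$.
\end{proof}

\subsection{A difference module and its stable subspaces}\label{subsecshid}

From \eqref{eqH} and the periodicity of $f$ we get
$$H_{d,m+1}(x+1)=H_{d,m}(x)-m\,u_d(x)-v_d(x),$$
where
$$u_d(x)=\sum_{a=1}^{Nd}\frac{Ndf(a)}{(Ndx+a)^2}\qquad\mbox{and}\qquad v_d(x)=\sum_{a=1}^{Nd}\frac{af(a)}{(Ndx+a)^2}.$$
Accordingly, let $S:\calM\to\calM$ be the additive map such that $S(RF)=R(x+1)S(F)$ for $R\in\Q(x)$, and
$$S\one=\one,\qquad S\mu=\mu+\one,\qquad Sh_{d,k}=h_{d,k}-u_d^{(k)}\mu-v_d^{(k)}\one.$$
For every $F\in\calM$ and $m\geq0$ we then have
\begin{equation}\label{eqshift}
(SF)_m(x)=F_{m+1}(x+1).
\end{equation}
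The map $S$ does not involve the values $Z(f,k)$. The next lemma is the only place where we need $f$ to be non-zero.

\begin{Lem}\label{lemstable}
Let $\calN$ be a non-zero $\Q(x)$-subspace of $\calM$ with $S\calN\subset\calN$. Then $\calN$ contains either $\one$, or $\mu+(c-x)\one$ for some $c\in\Q$.
\end{Lem}

\begin{proof}
Among the non-zero elements $G=v\one+u\mu+\sum c_{d,k}h_{d,k}$ of $\calN$, choose one with as few non-zero coefficients $c_{d,k}$ as possible. We first show that all $c_{d,k}$ vanish.

Suppose not, and scale $G$ so that one of them equals 1. The coefficient of $h_{d,k}$ in $SG-G$ is $c_{d,k}(x+1)-c_{d,k}(x)$. By minimality, $SG=G$. Hence all $c_{d,k}$ are constants, and comparing the coefficients of $\mu$ gives
$$u(x+1)-u(x)=U(x),\qquad\mbox{where }U=\sum_{d,k}c_{d,k}u_d^{(k)}.$$
All poles of $U$ lie in $[-1,0)$. If $u$ has a pole $\omega$, let $\omega_-$ and $\omega_+$ be the leftmost and rightmost poles of $u$ in $\omega+\Z$. Then $\omega_--1$ and $\omega_+$ are poles of $U$ that differ by a non-zero integer, which is impossible. So $u$ is a polynomial, and $U$ has no pole.

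On the other hand, let $a_0\leq N$ be the least positive integer with $f(a_0)\neq0$. Take $d$ maximal such that some $c_{d,k}$ is non-zero, and then $k$ maximal for this $d$. The function $u_d$ has a double pole at $-a_0/(Nd)$. For $d'<d$, every pole of $u_{d'}$ is at most $-a_0/(Nd')$, which is less than $-a_0/(Nd)$. Thus $U$ has a pole of order $k+2$ at $-a_0/(Nd)$, a contradiction.

We are left with $G=v\one+u\mu$. If $u=0$ then $\one\in\calN$. Otherwise we may take $u=1$, and then $SG-G=(v(x+1)-v(x)+1)\one$. Either this is non-zero and $\one\in\calN$, or $v(x)+x$ is constant.
\end{proof}

We also need to know that the shift almost preserves $\calL$.

\begin{Lem}\label{lemshift}
We have $\deg SF\leq\deg F$ for all $F\in\calM$. Moreover there is a non-zero polynomial $A\in\Q[x]$, whose degree does not depend on $n$, such that $A\cdot S\calL\subset\calL$.
\end{Lem}

\begin{proof}
We have $Q_d(x+1)=R_d(x)Q_d(x)$, where
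$$R_d=\frac1{A_d}\prod_{a=1}^{Nd}(Ndx+a)^2\qquad\mbox{and}\qquad A_d=\prod_{a=1}^{Nd}\big(Nd(x-n)+a\big)^2.$$
Leibniz's rule gives
$$Se_{d,k}=\sum_{j=0}^k\binom kjR_d^{(k-j)}e_{d,j}-(R_dQ_du_d)^{(k)}\mu-(R_dQ_dv_d)^{(k)}\one.$$
Since $R_d$, $u_d$ and $v_d$ have degree at most 0, we get $\deg Se_{d,k}\leq W$. Together with the formulas for $S\one$ and $S\mu$, this proves the first assertion.

The products $A_dR_d$, $A_dR_du_d$ and $A_dR_dv_d$ are polynomials. As $k<T$, it follows that $A_d^T\,Se_{d,k}\in\calL$. We take $A=\prod_{d=1}^JA_d^T$.
\end{proof}

\subsection{Pad\'e approximation and independence of the linear forms}\label{subsecpade}

Part $(i)$ of Proposition \ref{propdio} will come from the following interpolation statement.

\begin{Lem}\label{leminterp}
Let $\varphi_1,\ldots,\varphi_n\in\Q[x]$ satisfy $\varphi_m(m)=0$. There is $F\in\calL_D$ such that
$$F_m(x)=\varphi_m(x)\,\theta_0+O\big((x-m)^T\big)\qquad\mbox{for }1\leq m\leq n.$$
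\end{Lem}

\begin{proof}
{\bf Step 1:} A solution of the homogeneous problem.

Let $\calK$ be the $\Q[x]$-module of all $E\in\calL$ such that
\begin{equation}\label{eqpade}
E_m(x)=O\big((x-m)^T\big)\qquad\mbox{for }1\leq m\leq n.
\end{equation}
This Pad\'e approximation problem consists of $\delta Tn$ linear equations over $\Q$. The elements $\sum P_{d,k}e_{d,k}$ with polynomials $P_{d,k}$ of degree at most $\delta n/J$ form a space of dimension $JT(\lfloor\delta n/J\rfloor+1)>\delta Tn$. So $\calK$ contains a non-zero $E$ with
$$\deg E\leq W+\delta n/J\leq5N\sqrt\delta\,n.$$

\noindent{\bf Step 2:} Shifting this solution.

For $F\in\calM$ put $\sigma F=(x-n)^TA\cdot SF$, with $A$ as in Lemma \ref{lemshift}. We claim that $\sigma\calK\subset\calK$. Let $F\in\calK$. Then $A\cdot SF\in\calL$, so $(A\cdot SF)_n$ is a polynomial and $\sigma F$ satisfies \eqref{eqpade} at $m=n$. At the points $m<n$ it satisfies \eqref{eqpade} because of \eqref{eqshift}.

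The map $\sigma$ raises the degree by at most $T+\deg A$, which does not depend on $n$. Since $n$ is large, the elements $E,\sigma E,\ldots,\sigma^{q-1}E$ of $\calK$ all have degree at most $D$.

Let $\calN$ be their $\Q(x)$-span. As $\dim\calM=q$, some $\sigma^iE$ with $i\leq q$ is a combination of the preceding ones. Hence $\calN$ is stable under $S$. By Lemma \ref{lemstable}, it contains an element $G\in\calL$ such that either $G_m=1$ for all $m$, or $G_m=c-(x-m)$ for all $m$. In both cases $G_m$ has rational coefficients and vanishes at $m$ to order at most 1.

\medskip

\noindent{\bf Step 3:} Interpolation and reduction of the degree.

Since $\varphi_m(m)=0$, the Chinese remainder theorem provides $P\in\Q[x]$ such that $PG_m=\varphi_m+O((x-m)^T)$ for $1\leq m\leq n$. Write
$$PG=\sum_{i=0}^{q-1}(P_i+R_i^*)\,\sigma^iE,$$
where the $P_i$ are polynomials and the $R_i^*$ are rational functions of negative degree. Put
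$$F=PG-\sum_{i=0}^{q-1}P_i\,\sigma^iE=\sum_{i=0}^{q-1}R_i^*\,\sigma^iE.$$
The first expression shows that $F\in\calL$ and $F-PG\in\calK$, so $F$ has the required Taylor expansions. The second shows that $\deg F\leq D$.
\end{proof}

Given a row index $(m,t)$, apply Lemma \ref{leminterp} with $\varphi_m=(x-m)^t$ and $\varphi_{m'}=0$ for $m'\neq m$. We obtain a rational vector on which this row of $\Lambda_0$ takes the value 1, while all other rows of $\Lambda_0,\ldots,\Lambda_{\delta-1}$ vanish. Therefore the matrices $\Lambda_b$ have property $(i)$.

\subsection{Denominators and size of the coefficients}\label{subsecarith}

Let $\ell_j={\rm lcm}(1,\ldots,j)$, with $\ell_0=1$. We use Hanson's bound $\ell_j\leq3^j$ \cite{Hanson}. Put
$$\Pi=\prod_{j=1}^s\ell_{\lfloor D/j\rfloor},\qquad\mbox{so that}\qquad\log\Pi\leq D(1+\log s)\log3.$$
Recall that a polynomial is integer-valued if it maps $\Z$ into $\Z$.

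\begin{Lem}\label{lemdenom}
Let $P$ be an integer-valued polynomial of degree at most $D$. Then $\Pi\,P^{(t)}(m)\in\Z$ for all $m\in\Z$ and $0\leq t\leq s$.
\end{Lem}

\begin{proof}
Let $\nabla P=P(x+1)-P(x)$. On polynomials, $\frac{d}{dx}=\sum_{i\geq1}(-1)^{i-1}\nabla^i/i$. Hence $P^{(t)}(m)$ is an integer combination of numbers $1/(i_1\cdots i_t)$, where $i_1\geq\ldots\geq i_t\geq1$ and $i_1+\ldots+i_t\leq D$. Each $i_j$ is at most $D/j$, so it divides $\ell_{\lfloor D/j\rfloor}$.
\end{proof}

\begin{Lem}\label{lemsize}
Let $\Omega=s!\,c_0\Pi^4$. The entries of the matrices $\Omega\Lambda_b$ are integers of absolute value at most $s^{7D}$.
\end{Lem}

\begin{proof}
Every entry of $\Lambda_b$ has the form
\begin{equation}\label{eqentry}
\frac1{t!}\,\frac{d^t}{dx^t}\bigg(\binom xiY^{(k)}(x)\bigg)\bigg|_{x=m}
\end{equation}
with $i\leq D$ and $t+k\leq s$. Here $Y$ is $0$, $1$, $m$, or the coordinate on $\theta_b$ of some $Q_dH_{d,m}$. In all cases $\deg Y\leq W+s\leq D$.

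In the last case, put $y=Ndx$ and $w=Ndn\leq W/2$. By \eqref{eqH}, $c_0Y$ is an integer combination of the polynomials
$$\binom yw^2(x-m)^l\quad(1\leq l<s)\qquad\mbox{and}\qquad\bigg(\frac1{y-j}\binom yw\bigg)^2\quad(0\leq j<w).$$
The absolute values of the coefficients add up to $O(n^2)$, with a constant independent of $n$ and $m$. We have
\begin{equation}\label{eqbinom}
\frac1{y-j}\binom yw=\frac{j!\,(w-1-j)!}{w!}\binom yj\binom{y-j-1}{w-1-j}.
\end{equation}
The first factor on the right equals $\int_0^1\tau^j(1-\tau)^{w-1-j}d\tau$, so it is at most 1 and lies in $\ell_w^{-1}\Z$. Thus $c_0\ell_w^2Y$ is integer-valued, and so is $c_0\Pi^2Y$. Leibniz's rule and Lemma \ref{lemdenom}, applied to $\binom xi$ and to $c_0\Pi^2Y$, show that $\Omega$ is a denominator of \eqref{eqentry}.

For the size, note that $|\binom zl|\leq2^{r+l}$ whenever $|z|\leq r$ with $r$ an integer. On the circle $|x-m|=1$ we have $|x|\leq n+1\leq D$ and $|y|\leq W$. There $|\binom xi|\leq2^{2D}$, while $\binom yw$ and \eqref{eqbinom} are at most $2^{3W}$ in absolute value. Hence $Y=O(n^22^{6D})$ on this circle. By Cauchy's inequalities, \eqref{eqentry} is $O(n^22^{8D})$, and so at most $2^{9D}$ in absolute value.

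Finally, $\log s>6$ gives
$$\log(\Pi^42^{9D})\leq\big(4(1+\log s)\log3+9\log2\big)D\leq6.2\,D\log s.$$
The remaining factor $s!\,c_0$ does not depend on $n$, and the lemma follows.
\end{proof}

The matrices $L_b=\Omega\Lambda_b$ satisfy $(i)$ by \S\ref{subsecpade}, $(ii)$ by Lemma \ref{lemsize}, and $(iii)$ by Lemma \ref{lemrank}. Proposition \ref{propdio} is proved.

\section{A linear independence criterion modulo primes}\label{seccrit}

In Siegel's classical criterion, one bounds a non-zero integer determinant by using linear forms that are small in absolute value. In the next statement smallness is replaced by a loss of rank modulo primes.

\begin{Prop}\label{propcrit}
Let $L_0,\ldots,L_{\delta-1}$ be integer matrices of the same size, with $M$ rows and with entries at most $H$ in absolute value. Assume that the rows of $L_0$ are linearly independent modulo the $\Q$-span of the rows of the other matrices. Let $\calQ$ be a finite set of primes. For each $p\in\calQ$, let $\theta_{1,p},\ldots,\theta_{\delta-1,p}$ be integers, and let $r_p$ be the rank modulo $p$ of $L_0+\sum_{b\geq1}\theta_{b,p}L_b$. Then
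$$\sum_{p\in\calQ}(M-r_p)\log p\leq\delta M\log(\delta MH).$$
\end{Prop}

\begin{proof}
Let $\Gamma$ be the $\Z$-module generated by the rows of $L_1,\ldots,L_{\delta-1}$. It is free, of rank $\rho\leq(\delta-1)M$. Choose $\rho$ linearly independent rows among these generators. Together with the rows of $L_0$ they form a matrix of rank $M+\rho$. Select $M+\rho$ columns that give a non-zero minor $\Delta$. Then
$$|\Delta|\leq(M+\rho)!\,H^{M+\rho}\leq(\delta MH)^{\delta M}.$$

Keep the same columns, and replace the $\rho$ chosen rows by a $\Z$-basis of $\Gamma$. The new determinant $\Delta'$ is an integer that divides $\Delta$. Adding an element of $\Gamma$ to a row of $L_0$ does not change $\Delta'$. For $p\in\calQ$ we may therefore compute $\Delta'$ with $L_0+\sum_{b\geq1}\theta_{b,p}L_b$ in place of $L_0$. The resulting square matrix has corank at least $M-r_p$ modulo $p$, so $p^{M-r_p}$ divides $\Delta'$. Hence $\prod_{p\in\calQ}p^{M-r_p}\leq|\Delta|$.
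\end{proof}

\section{Deduction of the main results from Proposition \ref{propdio}}\label{secded}

\subsection{Proof of Theorems \ref{th1} and \ref{th2}}

Let $\delta\geq1$ be the dimension considered in Theorem \ref{th2}. Suppose that the theorem fails, so that
\begin{equation}\label{eqabsurd}
N\delta^{3/2}\log s<\frac{\eta s}{1000}.
\end{equation}
This forces $s>1000$, so Proposition \ref{propdio} applies for all large $n$. Since $\log s>6$, Eqns. \eqref{eqparam} and \eqref{eqabsurd} give $D<\eta sn/1000$.

By the prime number theorem, $\limsup_{x\to\infty}\frac1x\sum_{p\in\calP,\,p\leq x}\log p=\eta$. This remains true when $x$ is restricted to the multiples of $s/4$. So there are arbitrarily large $n$ with
$$\sum_{p\in\calP,\ p\leq sn/4}\log p\geq0.24\,\eta sn.$$
For such an $n$, let $\calQ$ be the set of $p\in\calP$ with $D<p\leq sn/4$. The primes up to $D$ contribute at most $D\log3$ to the last sum, whence
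$$\sum_{p\in\calQ}\log p\geq0.23\,\eta sn.$$

We apply Proposition \ref{propcrit} to the matrices of Proposition \ref{propdio}, with $H=s^{7D}$. For $p\in\calQ$,
$$M-r_p\geq\frac{(s-3)n}{2}-\frac{sn}{4}-D-1\geq0.24\,sn.$$
Moreover $M\leq sn/2$, and $\delta M\leq s^D$ because $n$ is large. We obtain
$$0.05\,\eta s^2n^2\leq\sum_{p\in\calQ}(M-r_p)\log p\leq\frac{\delta sn}{2}\cdot8D\log s\leq24\,N\delta^{3/2}sn^2\log s.$$
By \eqref{eqabsurd} the right-hand side is less than $0.024\,\eta s^2n^2$. This contradiction proves Theorem \ref{th2}.

For Theorem \ref{th1}, take $N=1$, $f=1$, and let $\calP$ be the set of all primes. Then $B_{j,f}=B_j$ for $j\geq2$. Hence $Z(f,k)=Z(k)$, which vanishes for even $k$.

\begin{Rem}
The exponent $2/3$ comes from the choice of $J$. Cancelling the poles of $J$ dilated functions requires degree about $Jn$, and solving \eqref{eqpade} requires degree about $\delta n/J$. The sum is smallest when $J$ is of order $\sqrt\delta$. Without dilations, that is with $J=1$, the same proof gives only the order $\sqrt{s/\log s}$.
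\end{Rem}

\subsection{Proof of Corollaries \ref{cor1} and \ref{cor2}}

For odd $k$ with $3\leq k\leq s$, let $\calP_k$ be the set of primes $p>s+1$ that do not divide $B_{p-k}$. Let $I$ be the set of those $k$ for which $\calP_k$ has upper density at least $1/s$. There are fewer than $s/2$ indices $k$, so the union of the $\calP_k$ with $k\notin I$ has upper density at most $1/2$. Its complement $\calP$ has upper density at least $1/2$, and $Z(k)=0$ in $\calA_\calP$ for $k\notin I$. Theorem \ref{th2} gives
$$1+\#I\geq\frac1{100}\Big(\frac{s}{2\log s}\Big)^{2/3}\geq\frac1{160}\Big(\frac{s}{\log s}\Big)^{2/3},$$
which is part $(i)$ of Corollary \ref{cor1}.

Now let $\calP$ be the set of primes in part $(ii)$. We may assume that its upper density $\eta$ is positive. For $f=1$ the dimension in Theorem \ref{th2} equals 1, so $\eta s/\log s\leq1000$.

Finally, let $\chi$ be as in Corollary \ref{cor2}, and put $f={\rm Tr}_{K/\Q}\circ\chi$. This function has period $N$ and rational values, and $f(1)=[K:\Q]\neq0$. The $\Q$-linear map ${\rm id}\otimes{\rm Tr}_{K/\Q}$ sends $Z(\chi,k)$ to $Z(f,k)$. Corollary \ref{cor2} therefore follows from Theorem \ref{th2}, applied to the set of all primes.

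\end{document}
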